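\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setenumerate{leftmargin=*}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\clJ}{\overline{J}}
\newcommand{\Lm}{\Lambda_-}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Normal regularity at a characteristic boundary]{Regularity at a characteristic
boundary for symmetric hyperbolic systems: a criterion and the rate of loss}
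\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L50, 35L60, 35B65, 35Q61}
\keywords{Symmetric hyperbolic system, characteristic boundary, loss of derivatives,
a priori estimates, quasilinear wellposedness}

\begin{document}

\begin{abstract}
We study symmetric hyperbolic systems with variable coefficients and maximally
dissipative conditions on a characteristic boundary of constant multiplicity. We attach
to the symbol a number $k\in\N\cup\{\infty\}$ and show that an $H^m$-solution requires
between $\lfloor m/k\rfloor$ and $\lceil m/k\rceil$ additional derivatives of the data.
In particular, no regularity is lost if and only if the characteristic polynomial is
divisible by its localization at the normal. The upper bound assumes that certain slow
modes split smoothly, and an example shows that this assumption cannot be omitted. The
lower bound excludes one explicit case, which cannot occur in both time directions.
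For quasilinear systems we prove local existence in $H^m$, $m>d/2+1$, under a rank
condition that covers the Maxwell and Euler equations, and norm inflation if $k\le m$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Many basic models of continuum physics are symmetric hyperbolic systems, and a solid
wall is usually a characteristic boundary for them. The solutions of some of these
systems keep the Sobolev regularity of their data up to the wall, while others lose
derivatives in normal direction. This decides in which spaces the nonlinear problem can
be solved. In this paper we identify the property of the symbol which separates the two
cases, and we compute the amount of the loss.

Let $G\subset\R^d$, $d\ge2$, be a bounded smooth domain with outer unit normal $\nu$,
and let $J=(0,T)$. We consider the problem
\begin{equation}\label{IBVP}
\left\{\begin{aligned}
 Lu:=A_0\partial_tu+\sum_{j=1}^dA_j\partial_ju+Bu&=f, &&x\in G,\ t\in J;\\
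 u&\in\cN(x), &&x\in\partial G,\ t\in J;\\
 u(0)&=u_0, &&x\in G.
\end{aligned}\right.
\end{equation}
The coefficients are smooth real $N\times N$ matrices on $\clJ\times\overline G$, the
$A_j$ are symmetric, and $A_0$ is positive definite. We write
$A(\kappa)=\sum_{j\ge1}\kappa_jA_j$ and $H(\kappa)=A_0^{-1}A(\kappa)$ for
$\kappa\in\R^d$. Our standing assumption is the usual one.
\begin{enumerate}
\item[(H)] On $\clJ\times\partial G$ the matrix $A(\nu)$ has constant rank $r$ with
$0<r<N$. The space $\cN(x)\subset\R^N$ depends smoothly on $x$ and is maximal among the
subspaces on which $A(\nu)v\cdot v\ge0$.
\end{enumerate}
The boundary condition is called conservative if $\cN$ has the same property for
$-A(\nu)$. Then the time reversed problem also satisfies (H).

The $L^2$-theory and the tangential regularity of \eqref{IBVP} are classical
\cite{LP,Rauch}. Tsuji \cite{Tsuji} and Majda and Osher \cite{MO} discovered that normal
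derivatives can be lost, and Ohno and Shirota \cite{OS} proved this for linearized
magnetohydrodynamics. The general theory \cite{Chen,Gues,MST,Secchi1,Secchi2} therefore
trades two tangential derivatives for each normal one, so that data in $H^{2m}$ yield
solutions in $H^m$. Sufficient conditions for the absence of a loss were given in
\cite{MO,Ohkubo1,Ohkubo2}; see also \cite{Schochet2} for systems with a vorticity
equation. Spitz \cite{Spitz1} pointed out that the conditions in \cite{MO,Ohkubo1} miss
the Maxwell equations with a perfectly conducting wall. He obtained full regularity for
these equations from their divergence structure and built a quasilinear theory on it
\cite{Spitz2}. To our knowledge, for general variable coefficient systems neither a
necessary and sufficient condition nor the rate of the loss has been known.

Both are determined by the waves which hit the boundary almost perpendicularly. Put
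$n=-\nu$, and let $\Sigma$ be the set of all $\sigma=(t,x,\omega)$ with $t\in\clJ$,
$x\in\partial G$, and a unit tangent vector $\omega$ at $x$. The matrices $H(\kappa)$
are selfadjoint for the scalar product $A_0v\cdot\overline w$. Let $\pi$ be the
corresponding orthogonal projection onto $\ker A(\nu)$. As $|\xi|\to\infty$, exactly
$N-r$ eigenvalues $\lambda_i(\xi)$ of $H(\omega+\xi n)$ stay bounded. We call them
\emph{slow}. By Rellich's theorem \cite[Section~II.6]{Kato} they are analytic in
$1/\xi$, so that
\begin{equation}\label{slow}
 \lambda_i(\xi)=\mu_i+c_i\xi^{-k_i}+O(|\xi|^{-k_i-1})
\end{equation}
with $c_i\ne0$ and $k_i\in\N$, unless $\lambda_i$ is constant and we put $k_i=\infty$.
The $\mu_i$ are the eigenvalues of $\pi H(\omega)$ on $\ker A(\nu)$. Their
multiplicities are locally constant on an open and dense set $\Sigma_0\subset\Sigma$.
We define the \emph{contact order} of $L$ by
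\[
 k=\min\{k_i(\sigma):\sigma\in\Sigma_0,\ 1\le i\le N-r\}.
\]
We call $L$ \emph{outgoing} if $k=1$ and $c_i>0$ whenever $\sigma\in\Sigma_0$ and
$k_i=1$. In this case the group velocities $\lambda_i'(\xi)$ of order $\xi^{-2}$ all
point out of $G$. Time reversal changes the signs of the $c_i$, so $L$ and its reversal
are never both outgoing.

The case $k=\infty$ can be read off from the polynomials
\[
 p(\tau,\kappa)=\det(\tau+H(\kappa)),\qquad
 p_\nu(\tau,\kappa)=\det\big((\tau+\pi H(\kappa))|_{\ker A(\nu)}\big).
\]
Up to a constant factor, $p_\nu$ is the localization of $p$ at $(0,\nu)$ in the sense of
\cite{ABG}. Lemma~\ref{LemDivision} shows that either $k\le r$ or $k=\infty$, and that
$k=\infty$ is equivalent to the following condition.
\begin{enumerate}
\item[(D)] The polynomial $p_\nu$ divides $p$ at every point of $\clJ\times\partial G$.
\end{enumerate}

For small $z$, let $\Pi(\sigma,z)$ be the spectral projection of $H(n+z\omega)$ for its
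$N-r$ eigenvalues near $0$. The upper bound will use that the slow modes split smoothly.
\begin{enumerate}
\item[(S)] Near each point of $\Sigma\times\{0\}$, the projection $\Pi$ is a sum of
smooth, mutually orthogonal projections $\Pi_j(\sigma,z)$ which commute with
$H(n+z\omega)$. One has $\pi H(\omega)\Pi_j(\sigma,0)=\mu^j(\sigma)\Pi_j(\sigma,0)$ with
smooth functions $\mu^j$ that are pairwise distinct on a dense set.
\end{enumerate}
This is a variant of the geometric regularity of \cite{MZ}. It holds if
$\Sigma_0=\Sigma$, as one sees by taking the Riesz projections of
$z^{-1}H(n+z\omega)$ on $\ran\Pi$. In particular, it holds for all systems with
characteristics of constant multiplicity.

We put $\|u(t)\|_m^2=\sum_{|\alpha|\le m}\|\partial^\alpha u(t)\|_{L^2}^2$, where
$\partial^\alpha$ includes time derivatives. As in \cite{Spitz1}, we use the space
$G_m=\bigcap_{j=0}^mC^j(\clJ,H^{m-j}(G))$ and the space $\tilde G_m$ of functions whose
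derivatives up to order $m$ belong to $L^\infty(J,L^2(G))$. The compatibility conditions
are recalled in Section~\ref{SecPrelim}. With the convention $m/\infty=0$, our main
result reads as follows.

\begin{theorem}\label{ThmLinear}
Assume \emph{(H)} and let $m\in\N$.
\begin{enumerate}
\item Assume \emph{(S)} and put $s=m+\lceil m/k\rceil$. Let $u_0\in H^s(G)$ and
$f\in H^s(J\times G)$ satisfy the compatibility conditions of order $s$. Then the
solution of \eqref{IBVP} belongs to $G_m$, and
\begin{equation}\label{MainEst}
 \sup_{t\in J}\|u(t)\|_m\le C\big(\|u_0\|_{H^s(G)}+\|f\|_{H^s(J\times G)}\big).
\end{equation}
\item Assume that $L$ is not outgoing, and let $s$ be an integer with
$m\le s<m+\lfloor m/k\rfloor$. Then there is a function $f\in H^s(J\times G)$,
vanishing near $t=0$, such that the solution of \eqref{IBVP} with $u_0=0$ does not
belong to $H^m(J\times G)$.
\end{enumerate}
\end{theorem}

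The two bounds differ by at most one derivative, and they agree if $k$ divides $m$. They
do not depend on the boundary condition or on $B$. We say that \eqref{IBVP} has
\emph{full regularity at level $m$} if the conclusion of part~(1) holds with $s=m$.

\begin{cor}\label{CorCriterion}
Assume \emph{(H)} and \emph{(S)}. If $L$ is not outgoing, the following are equivalent:
condition \emph{(D)}; full regularity at every level; full regularity at one level
$m\ge r$. For every $L$ with a conservative boundary condition, \emph{(D)} is equivalent
to full regularity in both time directions, at every level or at one level $m\ge r$.
The necessity of \emph{(D)} does not require \emph{(S)}.
\end{cor}

We next turn to the quasilinear problem
\begin{equation}\label{QL}
 A_0(t,x,u)\partial_tu+\sum_{j=1}^dA_j(t,x,u)\partial_ju=f(t,x,u),\qquad
 u|_{\partial G}\in\cN,\qquad u(0)=u_0.
\end{equation}
Here $A_j$ and $f$ are smooth on $\R\times\overline G\times\cU$ for an open set
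$\cU\subset\R^N$, the $A_j$ are symmetric, and $A_0>0$. We assume (H) for all $(t,x,v)$
with $x\in\partial G$ and $v\in\cN(x)\cap\cU$. The relevant case of (D) is the one in
which the slow waves are simply transported.
\begin{enumerate}
\item[(T)] At each such point there is a vector $\mathbf b$ tangent to $\partial G$ with
$\rank\big(A(\kappa)-(\mathbf b\cdot\kappa)A_0\big)\le r$ for all $\kappa\in\R^d$.
\end{enumerate}
Under (T) all slow eigenvalues equal $\mathbf b\cdot\omega$. Hence $k=\infty$, and (S)
holds with the single projection $\Pi$.

\begin{theorem}\label{ThmQL}
Let $m>d/2+1$ be an integer.
\begin{enumerate}
\item Assume \emph{(T)}. Let $u_0\in H^m(G)$ map $\overline G$ into $\cU$ and satisfy the
compatibility conditions of order $m$. Then \eqref{QL} has a unique solution in
$\tilde G_m$ on an interval $(0,T)$. The time $T$ and the norm of the solution are
controlled by $\|u_0\|_{H^m}$ and a compact subset of $\cU$ containing the range of $u_0$.
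\item Let $\bar u$ be a smooth solution for small $t\ge0$, and let $x_0\in\partial G$.
Assume that the principal part frozen at $(0,x_0,\bar u(0,x_0))$ has contact order
$k\le m$ on the tangent half-space and is not outgoing. Then for every small $\delta>0$
there is a smooth $u_0$, compatible to all orders and with
$\|u_0-\bar u(0)\|_{H^m}\le\delta$, for which \eqref{QL} has no solution on $(0,\delta)$
with $\|u-\bar u\|_{\tilde G_m}\le1/\delta$.
\end{enumerate}
\end{theorem}

\begin{rem}\label{RemMain}
\begin{enumerate}
\item Suppose that the eigenvalue $0$ of $H(n)$ continues to an eigenvalue
$\lambda(\kappa)$ of multiplicity $N-r$ near $n$. Then $k+1$ is the lowest degree
$\ge2$ occurring in the Taylor series of $\lambda$ at $n$, and (D), (T), and the
linearity of $\lambda$ are equivalent. For such systems Theorem~\ref{ThmQL} is a
dichotomy when $m\ge r$, up to the outgoing case.

\item Let $A_1,\dots,A_d$ be constant. Every unit vector is a normal of $G$, so (H)
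implies (T) with $\mathbf b=0$, for any $A_0$. This covers the Maxwell system with
arbitrary smooth symmetrizable material laws. The Euler equations with a slip condition
satisfy (T) with $\mathbf b$ the fluid velocity. The existence results in
\cite{Schochet1,Spitz2} thus have a common source.

\item Every finite $k$ occurs. Let $\mathsf Je_j=e_{k+1-j}$, $\mathsf Se_1=0$, and
$\mathsf Se_{j+1}=e_j$ in $\R^k$. The symmetric matrix
$\left(\begin{smallmatrix}\mathsf J(\xi+\eta\mathsf S)&\eta e_1\\
\eta e_1^T&0\end{smallmatrix}\right)$ has one slow eigenvalue. By the Schur complement
formula it equals $(-1)^k\eta^{k+1}\xi^{-k}(1+o(1))$.

\item The exceptions in Theorem~\ref{ThmLinear} are real. If $A(\nu)\ge0$, there is no
boundary condition, the energy inequality applies to every derivative, and nothing is
lost even if $k=1$. Proposition~\ref{PropCounter} gives a system which satisfies (D) and
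has no full regularity, so (S) cannot be omitted. We do not classify outgoing systems or
systems violating (S). In Theorem~\ref{ThmQL} we do not discuss time continuity of the
derivatives of order $m$ or continuous dependence.
\end{enumerate}
\end{rem}

We follow the scheme of \cite{Spitz1}: tangential energy estimates, a first order
estimate for the normal derivative which uses no boundary condition, and an induction.
The new ingredient is a substitute for the divergence. We divide $p$ by $p_\nu$ and
insert the symbol of the system into the quotient. The resulting operator commutes with
the system up to lower order terms and controls the characteristic components. In
Section~\ref{SecPrelim} we show algebraically that its energy flux through the boundary
is a time derivative, up to terms governed by $k$. Section~\ref{SecApriori} converts this
identity into a priori estimates, and Section~\ref{SecReg} contains the existence
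proofs. In Section~\ref{SecLoss} we construct boundary layers with tangential frequency
$\lambda$ and normal frequency almost $\lambda^{1+1/k}$. They come from characteristic
roots escaping to infinity, the mechanism behind the examples in \cite{MO,Tsuji}.

\textbf{Notation:} We write $x=(x',x_d)$, $D_j=-\ii\partial_j$, and
$\Lambda=(1-\Delta_{x'})^{1/2}$. A norm without index is the spatial $L^2$-norm, and
$\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\R^{d-1})$, linear in the first
entry. Real systems are complexified when convenient.

\section{Compatibility conditions, slow modes, and localization}\label{SecPrelim}

Differentiating the equation in \eqref{IBVP} or \eqref{QL}, one expresses
$\partial_t^ju(0)$ as a function $u^{(j)}$ of the data. The \emph{compatibility
conditions of order $s$} state that $u^{(j)}\in\cN$ on $\partial G$ for $0\le j<s$. The
function $u^{(j)}\in H^{s-j}(G)$ depends continuously on $u_0\in H^s(G)$ and
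$f\in H^s(J\times G)$ in the linear case, and on $u_0\in H^s(G)$ in the quasilinear case
if $s>d/2+1$. We use the following known result; see \cite{Rauch} for the first assertion
and \cite{Gues,MST,Secchi1} for the second.

\begin{theorem}\label{ThmKnown}
Assume \emph{(H)}. For $u_0\in L^2(G)$ and $f\in L^2(J\times G)$, problem \eqref{IBVP}
has a unique solution in $C(\clJ,L^2(G))$, which depends continuously on the data. If the
data are smooth and compatible to all orders, then $u\in C^\infty(\clJ\times\overline G)$.
The same is true for constant coefficients and compactly supported data on a half-space,
where the speed of propagation is finite.
\end{theorem}

Near $\partial G$ we use local coordinates in which $x_d$ is the distance to $\partial G$.
On the boundary the covector $(\eta,\xi)$ then corresponds to $\omega+\xi n$ with a
tangent vector $\omega$. All statements about $\omega$ extend by homogeneity to nonzero
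tangent vectors. We fix a partition of unity $(\chi_\iota)$ with $\chi_0$ supported in $G$
and the other functions supported in boundary charts. In a chart we extend the
coefficients to $\R^d_+$ by a cutoff, without preserving (H) outside of the chart.

Let $\beta(x)$ be the Euclidean projection onto $\cN(x)^\perp$. Maximality implies that
$\ker A(\nu)\subset\cN$. The next lemma is a version of arguments in \cite{RM,Spitz1}.

\begin{lem}\label{LemApprox}
Data in $H^s$ which are compatible of order $s$ are $H^s$-limits of smooth data which are
compatible to all orders. This holds for \eqref{IBVP}, and for \eqref{QL} if $s>d/2+1$.
On the half-space, a smooth compactly supported compatible $u_0$ can be approximated in
this way, with supports in a fixed compact set, also if the approximations have to be
compatible for a sequence of such equations converging in $C^\infty_{\rm loc}$ to the
given one.
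\end{lem}

\begin{proof}
Take any smooth approximations of the data. We correct $u_0$ successively for
$j=0,1,\dots$ by adding a smooth $h_j$ whose normal derivatives of order less than $j$
vanish on $\partial G$, and whose normal derivative of order $j$ is $\psi_j$. This does
not affect the traces of $u^{(0)},\dots,u^{(j-1)}$, and it changes the trace of $u^{(j)}$
by $(-H(n))^j\psi_j$. We take $\psi_0=-\beta u_0$. After this step (H) applies at the
boundary values. For $j\ge1$ the range of $H(n)^j$ is complementary to
$\ker A(\nu)\subset\cN$. So $\beta H(n)^j$ maps onto $\cN^\perp$ and has a smooth right
inverse, and we can achieve $\beta u^{(j)}=0$.

For $j<s$ the defect $\beta u^{(j)}$ tends to $0$ in $H^{s-j-1/2}(\partial G)$ along the
approximating sequence. The same is then true for $\psi_j$, and the trace theorem allows
us to choose $h_j\to0$ in $H^s$. For $j\ge s$ we take
$h_j=\psi_jx_d^j\chi(x_d/\epsilon_j)/j!$ with a cutoff $\chi$. Its norm in
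$H^s\cap C^{j-1}$ tends to $0$ with $\epsilon_j$. Thus $\sum_{j\ge s}h_j$ can be made
convergent in $C^\infty$ and arbitrarily small in $H^s$. The last assertion follows in the
same way, since the defects again tend to $0$.
\end{proof}

We come to the algebraic part. Fix $\sigma\in\Sigma$ and write $H_\xi=H(\omega+\xi n)$,
$z=1/\xi$, and
\[
 K(\sigma,z)=z^{-1}H(n+z\omega)\Pi(\sigma,z)=H_\xi\Pi .
\]
Then $K$ is holomorphic near $z=0$ and $K(\sigma,0)=\pi H(\omega)\pi$. On the line
$\kappa=\omega+\xi n$ we have $p=p_sp_f$, where $p_s$ and $p_f$ are the determinants of
$\tau+H_\xi$ on $\ran\Pi$ and on $\ker\Pi$. They are polynomials in $\tau$ whose
coefficients are Laurent series in $\xi$. We say that such an expression has
\emph{degree at most $e$} if it contains only terms $\tau^a\xi^b$ with $a+b\le e$. For
example, $p_f$ has degree at most $r$.

Let $q(\tau,\kappa)$ be the quotient in the division with remainder of $p$ by $p_\nu$, as
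polynomials in $\tau$. Since $p_\nu$ is monic, $q$ is a homogeneous polynomial of degree
$r$ in $(\tau,\kappa)$ with smooth coefficients. If $h_1,\dots,h_r$ are the nonzero
eigenvalues of $H(n)$, then
\begin{equation}\label{qn}
 q(\tau,n)=\prod_{i=1}^r(\tau+h_i),\qquad h:=q(0,n)\ne0 .
\end{equation}

\begin{lem}\label{LemDivision}
If $p_s-p_\nu=O(|\xi|^{-j})$ at $\sigma$ for some $j\in\N$, then $p_f-q$ has degree at
most $r-1-j$. Moreover, either $k\le r$ or $k=\infty$, and $k=\infty$ is equivalent
to \emph{(D)}.
\end{lem}

\begin{proof}
The difference $p_\nu-p_s$ has degree at most $N-r-1-j$. Because of
$p_\nu p_f=p+(p_\nu-p_s)p_f$, the function $p_f-q$ is the quotient of $(p_\nu-p_s)p_f$ by
$p_\nu$. As $p_\nu$ is monic of degree $N-r$ in $\tau$ and independent of $\xi$, the
division lowers the degree by $N-r$. This proves the first claim.

If $k>r$, we can take $j=r+1$ at each point of $\Sigma_0$. For fixed $\tau$ the polynomial
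\[
 p-p_\nu q=(p_s-p_\nu)p_f+p_\nu(p_f-q)
\]
then tends to $0$ as $\xi\to\infty$. So it vanishes, and (D) follows by continuity.
Conversely, under (D) the $N-r$ roots of $p_\nu$ are roots of $p$ for all $\xi$. They must
be the bounded ones, so that all slow eigenvalues are constant.
\end{proof}

The following identity is the core of the upper bound. We set
\[
 Q(\xi)=q(-H_\xi,\omega+\xi n),\qquad \Phi(\xi_1,\xi_2)=Q(\xi_1)H(n)Q(\xi_2).
\]
By \eqref{qn} the coefficient of $\xi^r$ in $Q$ is $h\pi$. Hence $\Phi$ has degree at most
$r-1$ in each variable. For a series $X$ in $\xi_1,\xi_2$ we denote by $X_{ab}$ the
coefficient of $\xi_1^{r-a}\xi_2^{r-b}$.

\begin{lem}\label{LemFlux}
Assume \emph{(S)}. There are matrix polynomials $X$ and $R$ of degree at most $r-1$ in
each of $\xi_1,\xi_2$, with smooth coefficients on $\Sigma$, such that
\begin{equation}\label{FluxId}
 \Phi=H_{\xi_1}X-XH_{\xi_2}+R,
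\end{equation}
$X_{1b}=\pi X_{1b}$, $X_{a1}=X_{a1}\pi$, and $R_{ab}=0$ for $a+b\le k$. Under \emph{(T)}
we have $\Phi=0$.
\end{lem}

\begin{proof}
By a partition of unity on $\Sigma$ it suffices to argue locally. We replace the functions
of $z$ by their Taylor series at $0$ and compute with formal series. We call a series $Y$
\emph{negligible} if $Y_{ab}\neq0$ only for $a,b\ge1$ and $a+b>k$. For $k=\infty$ this
means $Y=0$.

I) At points of $\Sigma_0$ the selfadjoint matrix $(K-\mu^j)\Pi_j$ has eigenvalues of
size $O(z^k)$. Its Taylor coefficients of order less than $k$ thus vanish there, and by
continuity everywhere:
\begin{equation}\label{block}
 (H_\xi-\mu^j)\Pi_j=(K-\mu^j)\Pi_j=O(z^k).
\end{equation}
It follows that $p_s-p_\nu=O(z^k)$. By Lemma~\ref{LemDivision}, the series
$Q-p_f(-H_\xi)$ has degree at most $r-1-k$. The Cayley--Hamilton theorem on $\ker\Pi$
yields
\[
 p_f(-H_\xi)=\sum_jQ_j(\xi),\qquad Q_j(\xi):=p_f(-H_\xi)\Pi_j .
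\]
The series $Q_j$ commutes with $H_\xi$ and starts with $h\Pi_j(\sigma,0)\xi^r$. Since
$\pi H(n)=H(n)\pi=0$, the difference of $\Phi$ and
$\sum_{i,j}Q_i(\xi_1)H(n)Q_j(\xi_2)$ is negligible.

II) We use the identities
\[
 (\xi_1-\xi_2)H(n)=H_{\xi_1}-H_{\xi_2},\qquad
 \frac1{\xi_1-\xi_2}=\frac{z_1z_2}{z_2-z_1},
\]
and the fact that a power series in $z_1,z_2$ which vanishes on the diagonal is divisible
by $z_2-z_1$. For the terms with $i=j$ we write
\[
 (\xi_1-\xi_2)Q_j(\xi_1)H(n)Q_j(\xi_2)
 =Q_j(\xi_1)\big[(H_{\xi_1}-\mu^j)-(H_{\xi_2}-\mu^j)\big]Q_j(\xi_2).
\]
By \eqref{block} the right-hand side is $\xi_1^r\xi_2^r$ times a power series whose terms
have total order at least $k$. Division by $\xi_1-\xi_2$ lowers this order by one and then
adds the factor $z_1z_2$. The terms with $i=j$ are therefore negligible.

For $i\ne j$ we have $Q_i(\xi)Q_j(\xi)=0$. So we can define
\[
 \tilde X=\sum_{i\ne j}\frac{Q_i(\xi_1)Q_j(\xi_2)}{\xi_1-\xi_2},\qquad\text{and}\qquad
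 H_{\xi_1}\tilde X-\tilde XH_{\xi_2}=\sum_{i\ne j}Q_i(\xi_1)H(n)Q_j(\xi_2).
\]
Only indices $a,b\ge1$ occur in $\tilde X$. The terms with $a=1$ have a left factor
$\Pi_i(\sigma,0)$, and those with $b=1$ have a right factor $\Pi_j(\sigma,0)$. We have
shown \eqref{FluxId} with $\tilde X$ and a negligible series in place of $X$ and $R$.

III) Let $X$ be the part of $\tilde X$ with $a,b\le r$. Taking the corresponding part of
the identity just shown, we obtain \eqref{FluxId} with additional terms in $R$. They are
$H(n)\tilde X_{r+1,b}$ at the position $(r,b)$ and $-\tilde X_{a,r+1}H(n)$ at $(a,r)$.
If $k\le r$, they are negligible.

If $k=\infty$, then $Q_j=Q\Pi_j$ and $H_\xi\Pi_j=\mu^j\Pi_j$. At points where the $\mu^j$
are distinct it follows that
\[
 Q_j(\xi)=Q(\xi)\prod_{i\ne j}\frac{H_\xi-\mu^i}{\mu^j-\mu^i}.
\]
So $Q_j$ contains no negative powers of $\xi$ on a dense set, and hence everywhere. Thus
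$\tilde X$ is a polynomial, and the additional terms vanish. Under (T) there is only one
projection, so that $X=R=0$.
\end{proof}

\section{A priori estimates}\label{SecApriori}

Let $|u(t)|_s$ be the sum of $\|\chi_0u(t)\|_s$ and of the $L^2$-norms of all derivatives
of $\chi_\iota u$, $\iota\ne0$, with respect to $(t,x')$ up to order $s$. The tangential
estimate is due to Rauch \cite{Rauch}. We recall the short proof.

\begin{lem}\label{LemTangential}
Smooth solutions of \eqref{IBVP} satisfy
$\sup_{t\in J}|u(t)|_s\le C(\|u(0)\|_s+\|f\|_{H^s(J\times G)})$.
\end{lem}

\begin{proof}
In a boundary chart, a smooth change of the unknown makes $\cN$ and $\ker A(\nu)$ constant.
Then $L=\operatorname{diag}(a,0)\partial_d+\mathcal T$, where $a(t,x')$ is invertible and
$\mathcal T$ is a first order operator in the fields
$Z=(\partial_t,\partial_1,\dots,\partial_{d-1},x_d\partial_d)$. Consequently
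$[Z_j,L]=M_jL+\mathcal T_j$ with a smooth matrix $M_j$ and another such operator
$\mathcal T_j$. By induction, $LZ^\alpha u$ is a smooth linear combination of the functions
$Z^{\alpha'}f$ and $Z^{\alpha'}u$ with $|\alpha'|\le|\alpha|$. The fields $Z$ preserve the
boundary condition. We apply the energy inequality to $Z^\alpha(\chi_\iota u)$ and
$\partial^\alpha(\chi_0u)$ for $|\alpha|\le s$, sum, and use Gronwall's inequality.
\end{proof}

To work at the level of first derivatives, we use the standard order reducing operator
$\Lm=\Lambda-\partial_d$ on $\R^d_+$. Its inverse
\[
 \Lm^{-1}w(x_d)=\int_0^\infty e^{-y\Lambda}w(x_d+y)\,dy
\]
maps $L^2$ into $H^1$ and commutes with all derivatives. Let $\mathcal A$ be the unital
algebra generated by $\Lm^{-1}\Lambda$ and $\Lm^{-1}\partial_j$, $1\le j\le d$. Its elements
are bounded on $L^2$ and on $H^1$. Calder\'on's theorem \cite{Calderon} states that
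$[\Lambda,c]$ is bounded on $L^2(\R^{d-1})$ with norm at most $C\|c\|_{W^{1,\infty}}$.
For $Z\in\{\Lambda,\partial_j\}$ we have
\[
 [\Lm^{-1}Z,c]=\Lm^{-1}[Z,c]+\Lm^{-1}[c,\Lm]\Lm^{-1}Z .
\]
The product rule for commutators thus gives
\begin{equation}\label{Comm}
 \|[Y,c]w\|_{H^1}\le C\|c\|_{W^{1,\infty}}\|w\|\qquad\text{for }Y\in\mathcal A.
\end{equation}
We also need the trace and interpolation inequalities on $\R_+$ in the scaled form
\begin{equation}\label{Trace}
 \varsigma^{2(l-j)-1}|g^{(j)}(0)|^2+\varsigma^{2(l-j)}\|g^{(j)}\|^2
 \le C\big(\|g^{(l)}\|^2+\varsigma^{2l}\|g\|^2\big),
\end{equation}
where $0\le j<l$ and $\varsigma>0$.

The next proposition extends \cite[Proposition~3.3]{Spitz1} from the Maxwell operator to
general systems. No boundary condition is imposed in it. We write $H_j=A_0^{-1}A_j$ and
$P=\partial_t+\sum_jH_j\partial_j$ in a boundary chart.

\begin{prop}\label{PropNormal}
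Assume \emph{(H)} and \emph{(S)}. For smooth $w$ supported in a fixed compact part of the
chart we have
\begin{align}\label{Normal}
 \|\partial_dw(t)\|^2&\le C_0\big(\|w(0)\|_1^2+\|\partial_tw(t)\|^2
   +\|\Lambda w(t)\|^2\big)\notag\\
 &\quad+C_1\int_0^t\big(\|w\|_1^2+\|Pw\|_1^2+\|\Lambda^{k+1}\Lm^{1-k}w\|^2\big)\,dt',
\end{align}
where the last term is absent if $k=\infty$. Under \emph{(T)}, the constant $C_0$ depends on
the coefficients only through bounds for $|A_j|$, $|A_0^{-1}|$, and $|h_i|^{-1}$. The
constant $C_1$ depends in addition only on the Lipschitz norms of the $A_j$.
\end{prop}

\begin{proof}
I) Let $\chi(x')$ be a cutoff in the chart which equals $1$ on the support of $w$. We
extend $Q$ to the interior by
\[
 Q(t,x,\kappa)=q\big(t,x';-H(t,x,\kappa),\kappa\big)
 =\sum_{|\alpha|=r}Q_\alpha(t,x)\kappa^\alpha .
\]
This matrix commutes with $H(t,x,\kappa)$ for all $x$ and $\kappa$. Put
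\[
 T_\alpha=D^\alpha\Lm^{1-r},\qquad U=\sum_{|\alpha|=r}\chi Q_\alpha T_\alpha w .
\]
Each $T_\alpha$ has the form $D_jY$ with $Y\in\mathcal A$. By \eqref{Comm}, its commutators
with Lipschitz functions are bounded on $L^2$. We compute
\begin{align*}
 PU=\sum_\alpha\Big(\chi Q_\alpha T_\alpha Pw+P(\chi Q_\alpha)\,T_\alpha w
 +\sum_j\chi\big([H_j,Q_\alpha]T_\alpha-Q_\alpha[T_\alpha,H_j]\big)\partial_jw\Big).
\end{align*}
The sum of the terms with $[H_j,Q_\alpha]$ vanishes since $[H(\kappa),Q(\kappa)]=0$. Hence
$\|U\|\le C_0\|w\|_1$ and $\|PU\|\le C_1(\|w\|_1+\|Pw\|_1)$. The energy identity yields
\begin{equation}\label{EnergyU}
 \frac d{dt}\int A_0U\cdot\overline U\,dx=\mathcal F+O\big(\|w\|_1^2+\|Pw\|_1^2\big),
 \qquad \mathcal F=\langle A_dU,U\rangle\big|_{x_d=0}.
\end{equation}

We next check that $U$ controls the normal derivative. If $\alpha$ contains a tangential
derivative, then $\|T_\alpha w\|\le C\|\Lambda w\|$. From $D_d=\ii(\Lm-\Lambda)$ we obtain
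$\|T_{re_d}w-\ii^{r-1}D_dw\|\le C\|\Lambda w\|$. By \eqref{qn}, the matrix $Q_{re_d}$ equals
$h$ plus a bounded multiple of $H_d$. Expressing $H_d\partial_dw$ through $Pw$, we infer
\begin{equation}\label{Elliptic}
 \|\partial_dw\|\le C_0\big(\|U\|+\|\Lambda w\|+\|\partial_tw\|+\|Pw\|\big).
\end{equation}

II) To treat $\mathcal F$, we introduce the traces
\[
 \theta_a=Y_aw|_{x_d=0},\qquad Y_a=\Lambda^{a-1}D_d^{r-a}\Lm^{1-r},\qquad 0\le a\le r.
\]
For $a\ge1$ the operator $Y_a$ belongs to $\mathcal A$, so that
\begin{equation}\label{theta}
 \|\theta_a\|_{H^{1/2}}^2\le C\|\Lambda Y_aw\|\,\|Y_aw\|_{H^1}
 \le C\|\Lambda w\|\,\|w\|_1 .
\end{equation}
The trace $\theta_0$ is not controlled and has to cancel exactly. Let $\alpha$ now denote
tangential multi-indices, and put $\Omega_j=D_j\Lambda^{-1}$. On the boundary we have
\[
 U=\chi h\pi\Lambda\theta_0+\sum_{a=1}^r\sum_{|\alpha|=a}
   \chi Q_{(\alpha,r-a)}\Omega^\alpha\Lambda\theta_a .
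\]
Since $A_d$ is symmetric and $\chi A_d\pi=0$, the first term does not contribute to
$\mathcal F$. Using $Q^TA_0=A_0Q$, we obtain
\begin{equation}\label{FluxForm}
 \mathcal F=\sum_{a,b=1}^r\ \sum_{|\alpha|=a,\,|\alpha'|=b}
 \big\langle\Omega^\alpha c_{\alpha\alpha'}\Omega^{\alpha'}\Lambda\theta_b,
   \Lambda\theta_a\big\rangle
\end{equation}
with matrices $c_{\alpha\alpha'}(t,x')$ such that
$\sum_{\alpha,\alpha'}c_{\alpha\alpha'}\eta^{\alpha+\alpha'}=\chi^2A_0\Phi_{ab}$ for
$|\eta|=1$ and each $(a,b)$.

Assume (T). Then $\sum c_{\alpha\alpha'}\Omega^{\alpha+\alpha'}=0$ by Lemma~\ref{LemFlux}.
So we may replace $\Omega^\alpha c_{\alpha\alpha'}$ by $[\Omega^\alpha,c_{\alpha\alpha'}]$
in \eqref{FluxForm}. As in \eqref{Comm}, this commutator maps $L^2$ into $H^1$. By duality
and interpolation it maps $H^{-1/2}$ into $H^{1/2}$, with a norm controlled by Lipschitz
norms. Therefore $|\mathcal F|\le C_1\|w\|_1^2$, and step~III) is not needed.

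III) In general we use the pseudodifferential calculus on $\R^{d-1}$. Let
$\mathcal X_{ab}(t)$ be first order operators with principal symbols
$\chi^2|\eta|X_{ab}(t,x',\eta/|\eta|)$. By Lemma~\ref{LemFlux} we can choose
$\mathcal X_{a1}$ with a right factor $\pi$ and $\mathcal X_{1b}$ with a left factor $\pi$,
where $\pi$ is cut off inside the chart. We define
\begin{equation}\label{BdryEnergy}
 \mathcal E=\sum_{a,b=1}^r\langle A_0\mathcal X_{ab}\theta_b,\theta_a\rangle,
 \qquad\text{so that}\qquad |\mathcal E|\le C\|\Lambda w\|\,\|w\|_1
\end{equation}
by \eqref{theta}. Apply $Y_a$ to $\partial_tw=Pw-\sum_jH_j\partial_jw$ and note that
$D_dY_a=\Lambda Y_{a-1}$. Estimate \eqref{Comm} then shows for $a\ge1$ that
\[
 \partial_t\theta_a=-\ii\Big(H_d\Lambda\theta_{a-1}+\sum_{j<d}H_jD_j\theta_a\Big)+e_a,
 \qquad \|e_a\|_{H^{1/2}}\le C(\|w\|_1+\|Pw\|_1).
\]
We insert this formula into the derivative of $\mathcal E$. The terms with $\theta_0$
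vanish because of the factors $\pi$. Up to $O(\|w\|_1^2+\|Pw\|_1^2)$, there remains a
second order form in $\theta_1,\dots,\theta_r$ with principal symbols
$\ii\chi^2|\eta|^2A_0(H_{\xi_1}X-XH_{\xi_2})_{ab}$. First order forms are bounded by
\eqref{theta}. Thus \eqref{FluxId} and \eqref{FluxForm} give
\begin{equation}\label{FluxDecomp}
 \mathcal F+\ii\frac{d\mathcal E}{dt}
 =\sum_{a+b>k}\langle\mathcal R_{ab}\theta_b,\theta_a\rangle
 +O\big(\|w\|_1^2+\|Pw\|_1^2\big)
\end{equation}
with second order operators $\mathcal R_{ab}$. The sum is empty if $k=\infty$.

Let $k\le r$ and $a'=\min\{a,k\}$. Then $Y_a=\Lambda^{a'-1}D_d^{k-a'}Y\Lm^{1-k}$ for some
$Y\in\mathcal A$. We apply \eqref{Trace} with $l=k$ and
$\varsigma=(1+|\eta|^2)^{(1+1/k)/2}$ to the tangential Fourier transform of
$Y\Lm^{1-k}w$. The result is
\[
 \|\theta_a\|_{H^{s_a}}\le C\big(\|w\|_1+\|\Lambda^{k+1}\Lm^{1-k}w\|\big),
 \qquad s_a=\frac12+\frac{a'-1/2}{k}.
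\]
If $a+b>k$, then $a'+b'>k$ and hence $s_a+s_b\ge2$. So the sum in \eqref{FluxDecomp} is
bounded by the integrand in \eqref{Normal}.

IV) We integrate \eqref{EnergyU}, using step~II) or \eqref{FluxDecomp}, and insert the
result into \eqref{Elliptic}. The term $\mathcal E(t)$ is handled by \eqref{BdryEnergy} and
Young's inequality. Finally,
$\|Pw(t)\|^2\le C_0\|w(0)\|_1^2+\int_0^t\|Pw\|_1^2\,dt'$. This proves \eqref{Normal}.
\end{proof}

We apply \eqref{Normal} to the functions $w=\partial^\alpha(\chi_\iota u)$ with
$|\alpha|\le m-1$ and $\iota\ne0$. The first line of its right-hand side involves, at time
$t$, one normal derivative less than the left-hand side. An induction over $\alpha_d$
therefore yields
\begin{align}\label{Higher}
 \|u(t)\|_m^2&\le C_0\big(\|u(0)\|_m^2+|u(t)|_m^2\big)\notag\\
 &\quad+C_1\sum_w\int_0^t\big(\|w\|_1^2+\|Pw\|_1^2
   +\|\Lambda^{k+1}\Lm^{1-k}w\|^2\big)\,dt'.
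\end{align}

\begin{theorem}\label{ThmApriori}
Assume \emph{(H)} and \emph{(S)}. Then \eqref{MainEst} holds with
$s=m+\lceil m/k\rceil$ for all smooth solutions of \eqref{IBVP}.
\end{theorem}

\begin{proof}
In \eqref{Higher} we have $\|w\|_1+\|Pw\|_1\le C(\|u\|_m+\|f\|_m)$. For $k<\infty$, put
$v=\partial_t^{\alpha_0}(\chi_\iota u)$ and $m'=m-\alpha_0$. Then
\[
 \|\Lambda^{k+1}\Lm^{1-k}w\|\le C\|\Lambda^{k+1}\Lm^{m'-k}v\| .
\]
If $m'\le k$, this is at most $C\|\Lambda^{m'+1}v\|$. If $m'>k$, we expand $\Lm^{m'-k}$ and
use \eqref{Trace} with $l=m'$ and the same $\varsigma$ as before. This gives the bound
$C(\|v\|_{H^{m'}}+\|\Lambda^{m'+m'/k}v\|)$. In both cases the term is at most
$C(\|u\|_m+|u|_s)$. The equation and the trace theorem bound $\|u(0)\|_s$ by the right-hand
side of \eqref{MainEst}. The claim now follows from Lemma~\ref{LemTangential} and
Gronwall's inequality.
\end{proof}

\section{Regularity of solutions}\label{SecReg}

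\begin{proof}[Proof of Theorem~\ref{ThmLinear}(1)]
Approximate the data in $H^s$ by Lemma~\ref{LemApprox}. The corresponding solutions are
smooth by Theorem~\ref{ThmKnown}, and they form a Cauchy sequence in $G_m$ by
Theorem~\ref{ThmApriori}. The limit is the $L^2$-solution of \eqref{IBVP} and satisfies
\eqref{MainEst}.
\end{proof}

The quasilinear result relies on the dependence of the constants stated in
Proposition~\ref{PropNormal}.

\begin{proof}[Proof of Theorem~\ref{ThmQL}(1)]
I) First let $u_0$ be smooth and compatible to all orders. Fix a compact set
$\cK\subset\cU$ containing a $\delta$-neighborhood of its range. We call a smooth function
$v$ on $[0,T']\times\overline G$, $T'\le1$, \emph{admissible} if it takes values in $\cK$,
satisfies the boundary condition, and fulfills $\partial_t^jv(0)=u^{(j)}$ for all $j$. We
insert $v$ into the coefficients and the right-hand side of \eqref{QL}. The resulting linear
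problem satisfies (H) and (T), and its formal time derivatives at $t=0$ are again the
$u^{(j)}$. By Theorem~\ref{ThmKnown} it has a smooth solution $u=\Psi(v)$.

We claim that for $M\ge m$
\begin{equation}\label{Tame}
 \|u(t)\|_M^2\le C_0+C_1\int_0^t\big(1+\|u\|_M^2+\|v\|_M^2\big)\,dt'.
\end{equation}
Here $C_0$ depends only on $M$, $\cK$, and $\|u_0\|_{H^M}$. The constant $C_1$ depends on
$M$, on $\cK$, and on a bound for $\|v\|_m$ if $M=m$, respectively for
$\|u\|_{M-1}+\|v\|_{M-1}$ if $M>m$.

To prove this, we use \eqref{Higher}, noting that $\|v\|_m$ controls the Lipschitz norm of
$v$. To bound $|u|_M$, we make $\cN$ constant in each chart by a change of the unknown that
is independent of $v$. We then apply the energy inequality to the tangential derivatives of
$\chi_\iota u$ and to all derivatives of $\chi_0u$. In both steps the error terms are
controlled by $\|f(v)\|_M$, $\|u\|_M$, and the $L^2$-norms of products
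\[
 \partial^\alpha\big(H_j(v)\big)\,\partial^{\alpha'}u,\qquad
 |\alpha|,|\alpha'|\le M,\quad|\alpha|+|\alpha'|\le M+1 .
\]
Recall that $H^a\cdot H^b\subset L^2$ if $a,b\ge0$ and $a+b>d/2$. For $M=m$ we measure both
factors in $\|\cdot\|_m$, which gives $a+b\ge m-1$. For $M>m$ we measure the factor with
fewer derivatives in $\|\cdot\|_{M-1}$, which gives $a+b\ge M-2\geq m-1$. The same rule
bounds $\|H_j(v)\|_M+\|f(v)\|_M$ by $C_1(1+\|v\|_M)$. This proves \eqref{Tame}.

II) Let $C_0\ge1$ be the constant for $M=m$ and put $\varrho^2=2C_0$. By \eqref{Tame} there
is a time $T>0$, depending only on $C_0$, $\cK$, and $\delta$, with the following property.
If $T'\le T$ and $v$ is admissible with $\|v\|_m\le\varrho$, then $u=\Psi(v)$ satisfies
\begin{equation}\label{Improved}
 \|u\|_m^2\le\tfrac34\varrho^2,\qquad |u-u_0|\le\delta/2 .
\end{equation}
In particular, $u$ is admissible. For small $T'$, a Borel sum of the series
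$\sum_jt^ju^{(j)}/j!$ provides such a function $v$. We iterate $\Psi$ starting from it.
Induction over $M$ in \eqref{Tame} bounds the iterates in every $G_M$, and the energy
inequality for differences shows that they converge in $C([0,T'],L^2)$. The limit is a
smooth solution of \eqref{QL} on $[0,T']$.

This solution continues to $[0,T]$. Indeed, as long as it is admissible with
$\|u\|_m\le\varrho$, it obeys the stronger bounds \eqref{Improved}, and \eqref{Tame} with
$v=u$ bounds all higher norms. It therefore extends smoothly to the endpoint of its
interval. Its value there is compatible to all orders, and we can restart the construction.

III) For $u_0\in H^m$ we use Lemma~\ref{LemApprox}. The approximating solutions exist on a
common interval and are bounded in $G_m$, hence in $W^{1,\infty}$. The energy inequality for
differences shows that they converge in $C(\clJ,L^2)$. The limit belongs to $\tilde G_m$ and
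solves \eqref{QL}. The same inequality gives uniqueness.
\end{proof}

\section{Loss of derivatives}\label{SecLoss}

Assume that $k<\infty$ and that $L$ is not outgoing. Choose $\sigma_0\in\Sigma_0$ and a slow
eigenvalue \eqref{slow} at $\sigma_0$ with $k_i=k$, and with $c_i<0$ if $k=1$. Put $c=c_i$.
Near $\sigma_0$, its limit $\mu_i$ continues to a smooth eigenvalue $\mu(\sigma)$ of constant
multiplicity. Let $\Pi_1(\sigma,z)$ be the corresponding Riesz projection of $K$ in
$\ran\Pi$. It is smooth in $\sigma$ and holomorphic in $z$, and $K-\mu$ is invertible on
$\ran(\Pi-\Pi_1)$. As in \eqref{block} we have
\begin{equation}\label{NormalForm}
 (K-\mu)\Pi_1=z^kC(\sigma,z)
\end{equation}
with a smooth matrix $C$, holomorphic in $z$, and $c$ is an eigenvalue of $C(\sigma_0,0)$.
Moving $\sigma_0$ slightly, we may assume that its time coordinate $t_0$ lies in $J$.

The equation $\rho^k=-\ii c$ has a root $\rho_0$ with $\operatorname{Im}\rho_0>0$. For
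$k\ge2$ this is true for both signs of $c$, and for $k=1$ we use $c<0$. Fix a small circle
$\Gamma$ around $\rho_0$ in the upper half-plane such that $\rho_0$ is the only zero of
$\det(1+\ii\rho^{-k}C(\sigma_0,0))$ on or inside $\Gamma$.

We shall also use the following observation. Suppose that every $f\in H^s(J\times G)$
vanishing for $t\le t_*$ produces a solution in $H^m(J\times G)$, where $t_*>0$ and $u_0=0$.
The closed graph theorem gives a corresponding estimate. Extending $f$ beyond a time
$t_0>t_*$ by reflection and using uniqueness, we obtain
\begin{equation}\label{Causal}
 \|v\|_{H^m((0,t_0)\times G)}\le C\|Lv\|_{H^s((0,t_0)\times G)}
\end{equation}
for all smooth $v$ which satisfy the boundary condition and vanish for $t\le t_*$. The
constant is independent of $t_0$.

\begin{proof}[Proof of Theorem~\ref{ThmLinear}(2)]
There is nothing to show if $k=\infty$. Otherwise we assume \eqref{Causal} with $t_*=t_0/2$
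and prove that $s\ge m+\lfloor m/k\rfloor$.

I) We work in a chart and write $y=(t,x')$ and $\sigma_0=(y_0,\eta_0)$. Let $\phi$ be a real
solution of $\partial_t\phi+\mu(y,\nabla_{x'}\phi)=0$ near $y_0$ with
$\nabla_{x'}\phi(y_0)=\eta_0$. All functions of $\sigma$ are evaluated at
$(y,\nabla_{x'}\phi)$. For $\epsilon\in(0,1)$ and large $\lambda$ we put
\[
 \gamma=\lambda^\epsilon,\qquad \Xi=\lambda(\lambda/\gamma)^{1/k},\qquad
 z=\frac{\lambda}{\Xi\rho}.
\]
For amplitudes $a(y,\rho)$ which are holomorphic in $\rho$ near $\Gamma$, we define
\[
 I[a]=e^{\ii\lambda\phi+\gamma(t-t_0)}\oint_\Gamma e^{\ii\Xi\rho x_d}a(y,\rho)\,d\rho,
 \qquad t\le t_0 .
\]
The symbols $O(\cdot)$ for amplitudes include all derivatives in $(y,\rho)$. Integration by
parts shows that $x_dI[a]=I[\ii\Xi^{-1}\partial_\rho a]$. We expand the coefficients of
$A_0^{-1}L$ in $x_d$ up to an error $O(x_d^M)$. For $a=O(1)$ this yields
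\[
 A_0^{-1}LI[a]=I[(W+\mathcal R)a]+O(\Xi^{1-M}),
\]
where
\[
 W=\gamma+\ii\lambda\partial_t\phi+\ii H\big(y,0,(\lambda\nabla_{x'}\phi,\Xi\rho)\big).
\]
Here $\mathcal R$ is a differential operator in $(y,\rho)$ with coefficients of size $O(1)$,
because each power of $x_d$ compensates the factors $\lambda$ and $\Xi$. Each derivative of
the last error term costs at most a factor $\Xi$.

II) The matrix $W$ commutes with $\Pi$ and $\Pi_1$. On $\ran\Pi$ it equals
$\gamma+\ii\lambda(K-\mu)$. Since $\lambda z^k=\gamma\rho^{-k}$, formula \eqref{NormalForm}
shows that $W=\gamma(1+\ii\rho^{-k}C)$ on $\ran\Pi_1$. The inverse of $W$ is
$O(\lambda^{-1})$ on $\ran(\Pi-\Pi_1)$ and $O(\Xi^{-1})$ on $\ker\Pi$. Moreover,
$(1-\pi)\Pi=O(z)$. For $y$ near $y_0$ and $\rho$ near $\Gamma$ we conclude
\begin{equation}\label{Winv}
 \gamma W^{-1}\to(1+\ii\rho^{-k}C)^{-1}\Pi_1\big|_{z=0}\ \text{ in }C^\infty,\qquad
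 (1-\pi)\gamma W^{-1}=O(\lambda/\Xi).
\end{equation}
Take an eigenvector $e$ of $C(\sigma_0,0)$ for $c$, and let $g(y)$ be $e$ times a cutoff
which equals $1$ at $y_0$ and has small support. Set
\[
 a=\sum_{j=0}^{M-1}(-W^{-1}\mathcal R)^j\gamma W^{-1}g
  =\gamma W^{-1}\big(g+O(\gamma^{-1})\big),\qquad v=\chi(x_d)I[a],
\]
with a cutoff $\chi$ equal to $1$ near $0$. Then $(W+\mathcal R)a=\gamma g+O(\gamma^{1-M})$,
and $I[g]=0$ by Cauchy's theorem. The derivatives of $\chi$ cause exponentially small
errors. Hence $\|Lv\|_{H^s}\le1$ for sufficiently large $M$ and $\lambda$.

III) By \eqref{Winv}, the contour integral in $I[a]$ converges as a function of $y$ and
$\Xi x_d$. At $y_0$ its limit is
\[
 \oint_\Gamma e^{\ii\rho\Xi x_d}\frac{\rho^k}{\rho^k+\ii c}\,d\rho\ e ,
\]
which is a nonzero multiple of $e^{\ii\rho_0\Xi x_d}e$. It follows that
$\|v\|_{H^m}\ge C^{-1}\Xi^{m-1/2}\gamma^{-1/2}$. We correct the boundary values by
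$v^\sharp=\chi(\lambda x_d)(1-\pi)v|_{x_d=0}$. The trace of $v-v^\sharp$ lies in
$\ker A(\nu)\subset\cN$, and \eqref{Winv} gives
\[
 \|v^\sharp\|_{H^{s+1}}\le C\lambda^{s+1/2}\,\frac\lambda\Xi\,\gamma^{-1/2}.
\]
Applying \eqref{Causal} to $v-v^\sharp$, we find $\Xi^{m+1/2}\le C\lambda^{s+3/2}$. We let
$\lambda\to\infty$ and then $\epsilon\to0$, and obtain $(m+\frac12)(1+\frac1k)\le s+\frac32$.
So the integer $s-m$ is larger than $m/k-1$, and hence at least $\lfloor m/k\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorCriterion}]
By Lemma~\ref{LemDivision}, condition (D) means $k=\infty$, and otherwise
$\lfloor m/k\rfloor\ge1$ for $m\ge r$. The number $k$ and condition (S) are invariant under
time reversal, and one of the two time directions is not outgoing. The assertions thus
follow from Theorem~\ref{ThmLinear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmQL}(2)]
I) Let $L_0$ be the frozen principal part on $\R^d_+$, with the boundary space $\cN(x_0)$. We
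first find a smooth solution $V$ of the homogeneous problem for $t\ge0$, compactly supported
in $x$ on bounded time intervals, with
\begin{equation}\label{Unbounded}
 \sup_{t\ge0}\|\partial_d^mV(t)\|=\infty .
\end{equation}
We use \eqref{NormalForm} for $L_0$. Take a real function
$\psi\in C_c^\infty((-1,0)\times\R^{d-1})$ with $\hat\psi(-\mu(\eta_0),\eta_0)\ne0$, and a
basis $(e_j)$ of $\cN(x_0)^\perp$. Let $V_j$ solve $L_0V_j=0$ with $\beta V_j=\psi e_j$ on the
boundary and $V_j=0$ for $t\le-1$. These functions exist and are smooth by
Theorem~\ref{ThmKnown}, applied after subtracting an extension of the boundary data. They are
bounded in $L^2$.

Suppose that \eqref{Unbounded} fails for each $V_j$. Let $\hat V_j(\tau,\eta,x_d)$ be the
Fourier transform of $e^{-\gamma t}V_j$ in $(t,x')$, where now $\gamma>0$ is small. Then
\begin{equation}\label{Plancherel}
 \sum_j\int\|\partial_d^m\hat V_j\|_{L^2(\R_+)}^2\,d\tau\,d\eta\le C/\gamma .
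\end{equation}
For almost all $(\tau,\eta)$, the function $\hat V_j$ solves
$(\gamma+\ii\tau+\ii H(\eta,D_d))\hat V=0$ with
$\beta\hat V(0)=\hat\psi(\tau-\ii\gamma,\eta)e_j$. By the energy identity, an $H^1$-solution
of this ordinary differential equation is determined by $\beta\hat V(0)$.

Let $\eta$ be near $\eta_0$ and $|\tau+\mu(\eta)|\le\delta_0\gamma$ for a small $\delta_0$. For
$\xi=\gamma^{-1/k}\rho$, the matrix $\gamma+\ii\tau+\ii H(\eta,\xi)$ acts on $\ran\Pi_1$ as
\[
 \gamma\big(1+\ii(\tau+\mu)/\gamma+\ii\rho^{-k}C(\eta,1/\xi)\big).
\]
By Rouch\'e's theorem it has a unit null vector $e\in\ran\Pi_1$ for some $\rho$ inside
$\Gamma$. We have $\beta e=\beta(\Pi-\pi)e=O(|\xi|^{-1})$. By uniqueness,
$e^{\ii\xi x_d}e$ is a linear combination of the $\hat V_j$ with coefficients of size
$O(|\xi|^{-1})$. Hence the integrand in \eqref{Plancherel} is at least $C^{-1}|\xi|^{2m+1}$ on
a set of measure $C^{-1}\gamma$. We infer $\gamma^{1-(2m+1)/k}\le C/\gamma$, which is false
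for small $\gamma$ since $m\ge k$. This proves \eqref{Unbounded}.

II) Use a chart centered at $x_0$ and a smooth matrix $\Theta(x)$ with $\Theta(x_0)=1$ and
$\Theta(x)\cN(x_0)=\cN(x)$ on $\partial G$. Put $\epsilon=\lambda^{d/2-m}$ and substitute
\[
 u(t,x)=\bar u(t,x)+\epsilon\Theta(x)w(\lambda t,\lambda x).
\]
As $\lambda\to\infty$, the equation for $w$ converges to $L_0w=0$ in $C^\infty_{\rm loc}$. By
Lemma~\ref{LemApprox} there are smooth functions $w_\lambda\to V(0)$ in $H^m$, with supports in
a fixed compact set, such that $u_0=\bar u(0)+\epsilon\Theta w_\lambda(\lambda\,\cdot)$ is
compatible to all orders. Let $C_*$ bound the effect of the chart and of $\Theta^{\pm1}$ on
$H^m$-norms. Multiplying $V$ by a constant, we can assume $C_*\|V(0)\|_{H^m}<\delta$. Then
$\|u_0-\bar u(0)\|_{H^m}\le\delta$ for large $\lambda$. By \eqref{Unbounded} there is a time
$t_1$ with $\|\partial_d^mV(t_1)\|>C_*/\delta$.

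Suppose that for all large $\lambda$ there is a solution $u$ with
$\|u-\bar u\|_{\tilde G_m}\le1/\delta$. These solutions are uniformly Lipschitz, so they stay in
a compact subset of $\cU$ for $t\le t_1/\lambda$. The functions
$u^a=\bar u+\epsilon\Theta V(\lambda\,\cdot,\lambda\,\cdot)$ are also uniformly Lipschitz for
such times, because $\epsilon\lambda\to0$. They satisfy the boundary condition, and they solve
the equation up to an error $o(\epsilon\lambda^{1-d/2})$ in $L^2(G)$. The energy inequality
gives $\|(u-u^a)(t_1/\lambda)\|=o(\epsilon\lambda^{-d/2})$. Thus $w(t_1)\to V(t_1)$ in
$L^2_{\rm loc}$. On the other hand, $\partial_d^mw(t_1)$ has norm at most $C_*/\delta$ on every
compact set. By weak lower semicontinuity this contradicts the choice of $t_1$.
\end{proof}

We finally show that (D) alone is not sufficient. As in the examples of Colombini, De Giorgi,
and Spagnolo \cite{CDS} for the Cauchy problem, we use small coefficients which oscillate
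rapidly in time.

\begin{prop}\label{PropCounter}
On the unit disc there is a smooth system with a conservative boundary condition which
satisfies \emph{(H)} and \emph{(D)}, but has full regularity at no level $m\in\N$.
\end{prop}

\begin{proof}
I) Let $x_1$ be the angle, $x_2$ the distance to the boundary, and
$\partial_\pm=\partial_1\pm\partial_2$. The unknowns are $u_*,u_\pm,F_-\in\R$ and
$F_+\in\R^2$. Near the boundary, $Lu=0$ reads
\begin{gather*}
 \partial_tu_*+\partial_+u_++\partial_-u_-=0,\\
 \partial_tu_++\partial_+u_*+\mathbf a\cdot\partial_1F_+=0,\qquad
 \partial_tF_++\mathbf a\,\partial_1u_+=0,\\
 \partial_tu_-+\partial_-u_*+\alpha\,\partial_1F_-=0,\qquad
 \partial_tF_-+\alpha\,\partial_1u_-=0,
\end{gather*}
where $\mathbf a(t)\in\R^2$ and $\alpha(t)=|\mathbf a(t)|$. We cut off the spatial part in the
interior and impose $u_*=0$ on the boundary. Then (H) holds with $r=2$, and the boundary
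condition is conservative. Condition (D) follows from
\[
 p_\nu=\tau^2(\tau^2-\alpha^2\eta^2),\qquad
 p=p_\nu\cdot(\tau^2-\alpha^2\eta^2-2\eta^2-2\xi^2).
\]
Choose cutoffs $\psi_j(t)\geq0$ with disjoint supports in a compact subset of $J$. We require
that $\psi_j=1$ on an interval $[t_j-2l_j,t_j]$, where $l_j$ is a fixed multiple of $j^{-2}$,
and that each derivative of $\psi_j$ grows at most polynomially in $j$. Put
\[
 \eta_j=2^j,\quad\vartheta_j=j^7,\quad\gamma_j=j^3,\qquad
 \mathbf a=\sum_j\psi_j\frac{\vartheta_j}{\eta_j}(\cos\vartheta_jt,\sin\vartheta_jt).
\]
Both $\mathbf a$ and $\alpha$ are smooth.

II) Fix a large $j$ and drop the index of $\eta_j,\vartheta_j,\gamma_j$. On $[t_j-2l_j,t_j]$ we
write $F_+$ in the orthonormal frame rotating with $\mathbf a$. The system then has constant
coefficients. For a solution proportional to $e^{zt+\ii\eta x_1+\zeta x_2}$, elimination of
$F_\pm$ gives
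\[
 u_\pm=-\frac{\ii\eta\pm\zeta}{a_\pm}\,u_*,\qquad
 a_-=z+\frac{\vartheta^2}z,\qquad a_+=z+\frac{\vartheta^2z}{z^2+\vartheta^2}.
\]
The equation for $u_*$ becomes
\begin{equation}\label{Quadratic}
 (a_++a_-)(\zeta^2-\eta^2)+2\ii\eta(a_--a_+)\zeta=za_+a_- .
\end{equation}
For $z=\ii\vartheta y$ we have $a_++a_-=\ii\vartheta g(y)$, where
$g(y)=2y-1/y-y/(y^2-1)$. The function $g$ has a zero $y_0\in(0,1)$ with $c_1=g'(y_0)>0$. Put
$c_0=1/y_0-y_0>0$ and $z_\pm=\ii\vartheta y_0\pm\gamma$. At $z=z_\pm$,
\[
 a_++a_-=\pm c_1\gamma(1+o(1)),\qquad 2\ii\eta(a_--a_+)=4c_0\vartheta\eta(1+o(1)),
\]
and the right-hand side of \eqref{Quadratic} is $O(\vartheta^3)=o(\gamma\eta^2)$. So
\eqref{Quadratic} has a root $\zeta_+$ for $z_+$ and a root $\zeta_-$ for $z_-$ with
\[
 \zeta_+=-\frac{4c_0}{c_1}\,j^4\eta\,(1+o(1)),\qquad
 \zeta_-=-\frac{c_1}{4c_0}\,j^{-4}\eta\,(1+o(1)).
\]
Let $w_\pm(x_2)$ be the corresponding decaying profiles with $u_*(0)=1$. The vector $w_+(0)$
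has size $j^4\eta/\vartheta$, and $w_-(0)$ has size $\eta/\vartheta$. Both profiles thus have an
$L^2$-norm comparable to $\Upsilon=j^2\eta^{1/2}/\vartheta$.

III) For $t\le t_j$ consider
\[
 v=\psi(t)\chi(x_2)e^{z_+(t-t_j)+\ii\eta x_1}(w_+-w_-),
\]
where $\psi$ increases from $0$ to $1$ on $[t_j-2l_j,t_j-l_j]$ and $\chi$ is a cutoff near $0$.
This function satisfies the boundary condition. Apart from the terms with derivatives of the
cutoffs, $Lv$ equals $-2\gamma\psi\chi e^{z_+(t-t_j)+\ii\eta x_1}w_-$. The terms with $\psi'$
carry the factor $e^{-\gamma l_j}$, which beats every power of $j$. Those with $\chi'$ are
smaller than every power of $\eta^{-1}$. On $(0,t_j)\times G$ we therefore have
\[
 \|v\|_{H^m}\ge C^{-1}(j^4\eta)^m\,\Upsilon\gamma^{-1/2},\qquad
 \|Lv\|_{H^m}\le Cj^3\eta^m\,\Upsilon\gamma^{-1/2}.
\]
As $j\to\infty$, this contradicts \eqref{Causal} with $s=m$.
\end{proof}

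\end{document}
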